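\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bU}{{\bf U}}
\newcommand{\bV}{{\bf V}}
\newcommand{\bJ}{{\bf J}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bS}{{\bf S}}
\newcommand{\bK}{{\bf K}}
\newcommand{\bM}{{\bf M}}
\newcommand{\be}{{\bf e}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\Ham}{\mathscr H}
\newcommand{\En}{\mathscr E}
\newcommand{\Imp}{\mathscr Q}
\newcommand{\Lag}{\mathscr L}
\newcommand{\Lin}{\mathscr A}
\newcommand{\Hess}{{\sf Hess}\,}
\newcommand{\Euler}{{\sf E}}
\newcommand{\nn}{{\sf n}}
\newcommand{\jj}{{\sf j}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
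\newcommand{\fq}{\mathfrak q}
\newcommand{\dif}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\id}{{\rm Id}}
\newcommand{\tr}{{\sf T}}

\begin{document}
\title{From modulational to spectral stability of periodic waves in Hamiltonian PDEs, with application to capillary fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weak hyperbolicity of Whitham's modulated equations is necessary for the spectral stability of a nondegenerate periodic wave in a Hamiltonian PDE [Benzoni-Gavage, Noble, and Rodrigues, J. Nonlinear Sci. 2014]. Results in the opposite direction have relied on integrability or on small amplitudes. Here a converse is proved for general nonlinearities, arbitrary amplitudes, and all Floquet exponents. For quasilinear Korteweg--de Vries equations, a wave is spectrally stable if and only if its modulated system is weakly hyperbolic and the Hessian of its action has exactly one negative eigenvalue. For the generalized Korteweg--de Vries equation with a convex or concave flux, hyperbolicity alone decides, as conjectured by Bronski, Johnson, and Kapitula. For the Euler--Korteweg system, strict hyperbolicity and a sign condition on one characteristic field imply spectral stability, and a counterexample shows that the scalar criterion does not carry over. In all these cases, nondegeneracy turns out to be a consequence of stability.
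\end{abstract}

\section{Introduction}

Modulated equations describe the response of a periodic wave to perturbations of very long wavelength. One thus expects them to provide necessary conditions for stability, and nothing more. Our purpose is to show that for equations of Korteweg--de Vries type, and to a large extent for capillary fluids, they decide the location of the whole spectrum.

\paragraph{Abstract framework} We consider systems
\begin{equation}\label{eq:abs}
\partial_t\bU=\partial_x(\bJ\,\Euler\Ham[\bU])\,,\qquad \bU\in\R^N,
\end{equation}
where $\Euler$ is the Euler operator, in either of the following cases:
$$\begin{array}{llll}
N=1,&\bU=v,&\bJ=1,&\Ham=\En(v,v_x),\\[4pt]
N=2,&\bU=(v,u),&\bJ=\begin{pmatrix}0&1\\1&0\end{pmatrix},&\Ham=\En(v,v_x)+\mathscr I(v,u).
\end{array}$$
We assume throughout that $\Ham$ is smooth, that $\En$ is even in $v_x$, and that $\partial_{v_x}^2\En>0$, $\partial_u^2\mathscr I>0$.

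\paragraph{Examples} All Korteweg energies $\En=f(v)+\frac12\kappa(v)v_x^2$ with $\kappa>0$ are allowed. For $N=1$, $\kappa=1$, $p=-f'$, we get the generalized Korteweg--de Vries equation
\begin{equation}\label{eq:gKdV}
\partial_tv+\partial_xp(v)=-\partial_x^3v\,.
\end{equation}
For $N=2$ we get the Euler--Korteweg system. It is written in mass Lagrangian coordinates if $\mathscr I=\frac12u^2$, and in Eulerian coordinates if $\mathscr I=\frac12vu^2$, with $v$ the density and $-u$ the velocity.

\medskip
Our starting point is \cite[Theorem 1]{BNR}, which extends results in \cite{OZ,Serre,JZB}. It says that the modulated system of a spectrally stable wave has real characteristic speeds, under two assumptions. Nearby waves must be parametrized by their wavenumber, mean value and mean impulse, and the co-periodic generalized kernel must have dimension $N+2$. A second test comes from the Hessian of the action $\Theta$ and its number $\nn(\Hess\Theta)$ of negative eigenvalues. In nondegenerate cases, $\nn(\Hess\Theta)=N$ implies co-periodic orbital stability, and an odd difference implies instability \cite{BJK,BMR}.

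Neither test says anything about intermediate Floquet exponents, and for other models these do carry instabilities \cite{NRS}. To our knowledge, stability for all exponents has been proved in our framework only for integrable equations, see e.g. \cite{BD,BDN}, and for small amplitudes \cite{GH,HK,ARS}. In the conclusion of the preprint version of \cite{BJK}, it was conjectured for \eqref{eq:gKdV} that there is spectrum off the imaginary axis if and only if the modulational index of \cite{BJ} is negative, that is, some characteristic speed is not real. Courant \cite{Courant} has recently found unstable two-pulse waves whose modulated system is hyperbolic, so this cannot hold for every flux.

In Section \ref{s:gen} we first show, with no nondegeneracy assumption, that stability implies $\det\Hess\Theta\neq0$, weak hyperbolicity, and $\nn(\Hess\Theta)=N$ (Theorem \ref{thm:nec}). We then prove that a sign condition on a $2\times2$ block of $\Hess\Theta$ implies stability for all Floquet exponents (Theorem \ref{thm:suf}). For $N=1$ the two results meet, and we obtain in Section \ref{s:KdV} the following equivalence (Theorem \ref{thm:KdV}).
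\begin{center}
\fbox{spectral stability $\iff$ weak hyperbolicity and $\nn(\Hess\Theta)=1$}
\end{center}
The index condition is automatic for convex or concave fluxes, which proves the conjecture in this case (Corollary \ref{cor}).

Section \ref{s:EK} deals with $N=2$. We obtain stability criteria valid at any amplitude (Theorem \ref{thm:EK}), and show that the analogue of the above equivalence is false (Proposition \ref{prop:cex}). We do not get a complete characterization for $N=2$; the remaining case is described at the end of that section.

The proof of Theorem \ref{thm:suf} recasts the spectral problem as that of a string whose mass is positive except at the two extrema of the profile. For $N=1$ this is a folded version of the cubic string \cite{LS}. Counting Krein signatures by means of Morse indices is standard \cite{HK,BJK}. The new point is the construction, for each Floquet exponent, of a frequency at which the relevant Morse index drops from two to one.

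\section{Modulated equations and the whole spectrum}\label{s:gen}

\subsection{General material}

\paragraph{Traveling wave solutions} When $N=1$ we set $u:=v/2$, so that the impulse $\Imp=\frac12\bU\cdot\bJ^{-1}\bU$ equals $vu$ in both cases. Profiles of speed $c$ solve
\begin{equation}\label{eq:prof}
\Euler\Lag[\bU]=0\,,\quad v_x\,\partial_{v_x}\Lag-\Lag=\mu\,,\qquad \Lag:=\Ham+c\Imp-\bl\cdot\bU\,.
\end{equation}
Along a profile $u$ is a smooth function of $v$, and $v$ solves a reversible planar Hamiltonian system.

From now on, $\bU$ is a nonconstant profile of minimal period $\Xi$, and primes denote $x$-derivatives. After a translation, $v$ is even and $\varphi:=v'$ is positive on $(0,\Xi/2)$, with simple zeros at the \emph{turning points} $x\in\frac\Xi2\Z$. We write
$$v_-=v(0),\quad v_+=v(\Xi/2),\quad \ell_-=v-v_-,\quad \ell_+=v_+-v,$$
$$\kappa=\partial^2_{v_x}\En(v,\varphi),\qquad \varrho=\partial_u^2\mathscr I(v,u).$$
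Nearby even profiles are parametrized by $\bp=(\mu,\bl,c)$. The action $\Theta(\bp)=\int_0^\Xi(\Lag+\mu)\,\dif x$ satisfies \cite{BNR13,BMR}
\begin{equation}\label{eq:grad}
\nabla\Theta=\int_0^\Xi\be(\bU)\,\dif x\,,\qquad \be(\bU):=(1,-\bU,\Imp(\bU))\,.
\end{equation}

Many integrands below are quotients of smooth functions by powers of $\varphi$. Their integrals are Hadamard finite parts: we remove the intervals of radius $\varepsilon$ centered at the turning points, and keep the constant term as $\varepsilon\to0$. The symbol $\oint$ denotes such an integral over a period. The finite part of a derivative is given by boundary values, so integration by parts is allowed.

\paragraph{Linearized problem} Let $\bA=\Hess(\Ham+c\Imp)[\bU]$ and $\Lin=\partial_x\bJ\bA$. We call a function \emph{$\nu$-periodic} if translation by $\Xi$ multiplies it by $\ee^{i\nu}$. The spectrum of $\Lin$ on the line is the union over real $\nu$ of its $\nu$-periodic eigenvalues \cite{Gardner}, which form a discrete set for each $\nu$ \cite[Appendix B.1]{BNR}. The wave is \emph{spectrally stable} if this spectrum is purely imaginary.

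For a perturbation $\bV=(\dot v,\dot u)$ we set
$$\xi:=\dot v/\varphi\,,\qquad w:=\dot u-\xi u'\,,\qquad\mbox{so that}\quad \bV=\xi\bU'+(0,w)\,.$$
If $N=1$, then $\bV=\dot v$, $\dot u:=\dot v/2$, and all terms involving $w$ or $\varrho$ are to be omitted. Completing the square in $\dot u$ and using $\bA\bU'=0$, we find
\begin{equation}\label{eq:A}
\bU'\cdot\bA\bV=-(\kappa\varphi^2\xi')'\,,\qquad (\bA\bV)_2=\varrho w\,.
\end{equation}
For smooth $\nu$-periodic $\bV$, with the smooth coefficient $q=(\kappa\varphi')'/\varphi$,
\begin{equation}\label{eq:a}
\fa[\bV]:=\oint\overline\bV\cdot\bA\bV=\oint\kappa|\dot v'|^2+q|\dot v|^2+\varrho|w|^2=\oint\kappa\varphi^2|\xi'|^2+\varrho|w|^2\,.
\end{equation}
The middle expression extends $\fa$ to $(\dot v,w)\in H^1\times L^2$. The last one shows that $\fa\geq0$ when $\dot v$ vanishes at the turning points.

\paragraph{Modulated equations} With $k=1/\Xi$ and brackets for mean values, Whitham's system in \cite{BNR} reads, by \eqref{eq:prof},
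$$\partial_Tk+\partial_X(ck)=0,\quad\partial_T\langle\bU\rangle=\partial_X(\bJ\bl-c\langle\bU\rangle),\quad\partial_T\langle\Imp\rangle=\partial_X(\mu-c\langle\Imp\rangle).$$
By \eqref{eq:grad} it takes the form found in \cite{BNR13},
\begin{equation}\label{eq:W}
\Hess\Theta\,(\partial_T+c\,\partial_X)\bp=\Xi\,\bS\,\partial_X\bp\,,\qquad \bS=\begin{pmatrix}0&0&1\\0&-\bJ&0\\1&0&0\end{pmatrix}.
\end{equation}
The characteristic speeds are $c-\Xi/\sigma$, where $\sigma$ runs over the eigenvalues of $\bS^{-1}\Hess\Theta$. We call \eqref{eq:W} \emph{weakly hyperbolic} if these eigenvalues are real and nonzero, and \emph{strictly hyperbolic} if they are also simple.

We identify $Y=(\delta\mu,\delta\bl,\delta c)\in\R^{N+2}$ with the polynomial $\pi=\be(\cdot)\cdot Y$. These polynomials form the space $\Pi$ spanned by $1,v,u,vu$. Let $\bK:=-\Hess\Theta$, viewed as a quadratic form on $\Pi$, and $\be_u:=\partial_u\be$.

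\begin{lemma}\label{lem:K}
We have $\bK=\oint{\bf k}$, with ${\bf k}:=\be\be^\tr/(\kappa\varphi^2)+\be_u\be_u^\tr/\varrho$. In other words,
\begin{equation}\label{eq:K}
\bK[\pi]=\oint\frac{\pi(\bU)^2}{\kappa\varphi^2}+\frac{\pi_u(\bU)^2}{\varrho}\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\bV$ and $\delta\Xi$ be the derivatives of the profile and of its period in the direction $Y$. Differentiating \eqref{eq:prof} gives $\kappa\varphi^2\xi'=\pi(\bU)$ and $\varrho w=-\pi_u(\bU)$. Moreover $\xi(x+\Xi)=\xi(x)-\delta\Xi$. If $x_0$ is not a turning point, \eqref{eq:grad} yields
$$\Hess\Theta[Y]=\pi(\bU(x_0))\,\delta\Xi+\int_{x_0}^{x_0+\Xi}\xi\,\pi(\bU)'+\pi_u(\bU)\,w\,,$$
and it remains to integrate by parts.
\end{proof}

Since $\ell_-\ell_+/\varphi^2$ is smooth and positive, the associated bilinear form satisfies
\begin{equation}\label{eq:pos}
\bK(\ell_-\beta,\ell_+\beta)>0\quad\mbox{for every nonzero }\beta=b_0+b_1u\,.
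\end{equation}
Note also that $\bS^{-1}\be=(\Imp,\bJ^{-1}\bU,1)$ and $\bS^{-1}\be_u=(v,1,0,0)$, whence
\begin{equation}\label{eq:null}
\be\cdot\bS^{-1}\be=\be\cdot\bS^{-1}\be_u=\be_u\cdot\bS^{-1}\be_u=0\,,\qquad{\rm tr}\,(\bS^{-1}\bK)=0\,.
\end{equation}

\paragraph{Low frequency analysis} The equation $\Lin\bV=z\bV$ is a regular first order system for $(\dot v,\dot v',\bA\bV)$, whose coefficients are affine in $z$.

\begin{lemma}\label{lem:M}
For $z\neq0$, the monodromy matrix of this system is similar to that of
\begin{equation}\label{eq:Y}
Y'=-z\,\bS^{-1}{\bf k}\,Y\,,
\end{equation}
where $\varphi Y$ is required to be smooth. The latter is an entire function $\bM(z)=\id+z\,\bS^{-1}\Hess\Theta+O(z^2)$.
\end{lemma}
\begin{proof}
Define $Y=(\delta\mu,\delta\bl,\delta c)$ by
$$\delta c=-z\xi\,,\qquad\delta\bl=\bA\bV+\delta c\,\bJ^{-1}\bU\,,\qquad\be\cdot Y=\kappa\varphi^2\xi'\,.$$
This change of unknown is invertible when $z\varphi\neq0$. We have
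$$\delta c'=-z\,\frac{\be\cdot Y}{\kappa\varphi^2}\,,\qquad\delta\bl'=\delta c'\,\bJ^{-1}\bU+z\,\bJ^{-1}(0,w)\,.$$
By \eqref{eq:A}, $\varrho w=-\be_u\cdot Y$ and $\be\cdot Y'=0$. With \eqref{eq:null}, this is \eqref{eq:Y}.

Now fix the value of $Y$ at a point where $\varphi\neq0$. Then $\varphi Y$ is smooth in $x$ and holomorphic in $z$, except possibly for a simple pole at $z=0$. The Laurent coefficients satisfy $Y_j'=-\bS^{-1}{\bf k}Y_{j-1}$ off the turning points. A piecewise constant function whose product with $\varphi$ is smooth must be constant. Hence $Y_{-1}=0$, $Y_0$ is constant, and the increment of $Y_1$ over a period is $-\bS^{-1}\bK Y_0$.
\end{proof}

\subsection{What spectral stability implies}

\begin{theorem}\label{thm:nec}
If the wave is spectrally stable, then $\Hess\Theta$ is nonsingular, \eqref{eq:W} is weakly hyperbolic, and $\nn(\Hess\Theta)=N$.
\end{theorem}
\begin{proof}
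We first use an argument that is classical for hyperbolic polynomials. For small $z$ with ${\rm Re}\,z>0$, the eigenvalues of $\bM(z)$ are of the form $\ee^{i\nu(z)}$, where each $\nu$ is a Puiseux series vanishing at $0$. Stability means that $\nu(z)$ is never real there. So $\nu\not\equiv0$, and $i\nu(z)\sim\alpha z^s$ with $\alpha\neq0$. If $s>1$, or if $s=1$ and $\alpha\notin\R$, then ${\rm Im}\,\nu$ changes sign on small half-circles, which is excluded. On the other hand, every eigenvalue $\sigma$ of $\bS^{-1}\Hess\Theta$ gives a branch $i\nu=\sigma z+o(z)$, by Lemma \ref{lem:M}. Therefore $\sigma$ is real and nonzero.

By \eqref{eq:K}, $\bK$ is positive on the $N$-dimensional space of polynomials vanishing at $\bU(0)$ and $\bU(\Xi/2)$. Thus $\nn(\Hess\Theta)\geq N$. Assume that the inequality is strict, so that $\bK$ is nondegenerate and has at most one negative direction.

Through $\pi\mapsto(\pi(\bU),\pi_u(\bU))$, formula \eqref{eq:K} extends $\bK$ to all pairs $(f_1,f_2)$ of smooth, real, even, periodic functions. The extended form has two negative directions. Indeed, take $f_2=0$ and $0\leq f_1\leq1$, equal to $1$ within distance $\delta$ of one turning point and to $0$ beyond distance $2\delta$. The value of the form then tends to $-\infty$ as $\delta\to0$. Consequently, some negative pair $(f_1,f_2)$ is orthogonal to $\Pi$.

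Orthogonality to $1$ means that $f_1/(\kappa\varphi^2)$ has an odd periodic primitive $\xi$. With $w=-f_2/\varrho$, the function $\bV=\xi\bU'+(0,w)$ is smooth and even, and $\fa[\bV]<0$ by \eqref{eq:a}. Integrating by parts, we get $\oint\nabla\pi(\bU)\cdot\bV=0$ for all $\pi\in\Pi$, that is,
\begin{equation}\label{eq:constr}
\oint\bV=0\,,\qquad\oint\bJ^{-1}\bU\cdot\bV=0\,.
\end{equation}
By Appendix \ref{a:real}, $\Lin$ then has a positive co-periodic eigenvalue, a contradiction.
\end{proof}

\begin{remark}\rm
The first argument applies for any $N$, under the structural assumption of \cite[Appendix B]{BNR}. Suppose that the Floquet multiplier $1$ of the profile ODE has algebraic multiplicity two. Then there are $N+2$ branches $\nu(z)$, and stability forces $s\leq1$ for each of them. The co-periodic Evans function thus vanishes to order at most $N+2$ at $z=0$, and this order is the dimension of the generalized kernel \cite{Gardner}. For such orbits, the kernel assumption in \cite[Theorem 1]{BNR} can be dropped, since the parametrization assumption made there gives the opposite inequality.
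\end{remark}

\subsection{A converse}

For a nonzero affine function $\ell=\ell(v)$, we consider the plane
$$\Pi_\ell:=\{\ell(v)\,(b_0+b_1u)\,;\;b_0,b_1\in\R\}\subset\Pi\,.$$

\begin{theorem}\label{thm:suf}
Assume that $\Hess\Theta$ is nonnegative on $\Pi_\ell$ for some affine function $\ell$ that is positive on $[v_-,v_+]$. Then the wave is spectrally stable.
\end{theorem}

The rest of this section is devoted to the proof.

\paragraph{Reduction to a Morse index bound} For $\nu\notin2\pi\Z$, $\partial_x$ is invertible on $\nu$-periodic functions. On them we define the Hermitian forms
$$\fb[\bV]:=\oint\overline\bV\cdot i\partial_x^{-1}\bJ^{-1}\bV\,,\qquad\fh_\tau:=\fa-\tau\fb\quad(\tau\in\R)\,,$$
and we denote by $\nn$ the maximal dimension of a negative subspace. We shall prove the following claim.
\begin{equation}\label{eq:claim}
\begin{minipage}{0.85\textwidth}\em
For every $\nu\in(0,\pi)$ there is $\tau>0$ such that $\nn(\fh_\tau)\leq1$, both on $\nu$-periodic and on $(-\nu)$-periodic functions.
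\end{minipage}
\end{equation}

Let us check that this implies the theorem. Complex conjugation changes $(\nu,\tau)$ into $(-\nu,-\tau)$. So for $0<|\nu|<\pi$, both $\fh_\tau$ and $\fh_{-\tau}$ have index at most one.

By contrast, $\nn(\fa)\geq2$. Indeed, $\fa$ vanishes on the plane of $\nu$-periodic functions $\xi\bU'$ with $\xi$ constant between turning points. No nonzero element of this plane is in the kernel of $\fa$, because $\dot v$ would then be $C^1$, forcing $\xi$ to be constant and $\ee^{i\nu}=1$.

Suppose that $\Lin\bV=i\tau_0\bV$ with $\bV\neq0$ and $\tau_0\notin\R$. Then $\fa(\cdot,\bV)=\tau_0\fb(\cdot,\bV)$, hence $\fa[\bV]=\fb[\bV]=0$. For both forms $\fh_{\pm\tau}$, the vector $\bV$ is thus isotropic, and its orthogonal is the same hyperplane $\ker\fb(\cdot,\bV)$. A form of index at most one is nonnegative on the orthogonal of an isotropic vector that is not in its kernel. So $\fa=\frac12(\fh_\tau+\fh_{-\tau})$ is nonnegative on a hyperplane, a contradiction.

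Finally, a zero $z\notin i\R$ of $\det(\bM(z)-\ee^{i\nu})$ persists when $\nu$ is perturbed. This takes care of $\nu=0$ and $\nu=\pi$.

\paragraph{The string} Let
$$a=\begin{pmatrix}1\\u\end{pmatrix},\quad a_\infty=\begin{pmatrix}0\\1\end{pmatrix},\quad m=\frac{aa^\tr}{\kappa\varphi^2}+\frac{a_\infty a_\infty^\tr}{\varrho}\,,\quad\jj=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.$$
We shall use repeatedly that $\jj^2=\id$, and that $W\jj W=(\det W)\,\jj$ for symmetric $W$.

Let $\mathscr P_\nu$ be the space of functions $(\zeta_1/\varphi)\,a-\zeta_2\,a_\infty$ with $\zeta_1,\zeta_2$ smooth and $\nu$-periodic. These are the $\nu$-periodic functions whose only singularities are simple poles at the turning points, with residues parallel to $a$. To a smooth $\bV$ we associate the element $P$ given by $\zeta_1=\dot v$, $\zeta_2=\partial_x^{-1}\dot u$. Then $P'=\xi'a-wa_\infty$, and
\begin{equation}\label{eq:string}
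\fa[\bV]=\oint P'^*m^{-1}P'\,,\qquad\fb[\bV]=\oint\varphi\,P^*\jj P\,.
\end{equation}
If $N=1$, $m$ has rank one and is inverted on its range, which contains $P'$.

By \eqref{eq:K}, our assumption says that $F:=\oint\ell^2m$ is a nonpositive matrix. Let $W$ be the odd periodic matrix function defined by
$$W'=\ell^2m-F/\Xi\,.$$
Near a turning point $x_0$ we have $W=-C\,a(x_0)a(x_0)^\tr/(x-x_0)+W_0$, where $C>0$ and $W_0$ is smooth and odd about $x_0$.

We claim that $b^\tr W'(x)b>0$ whenever $b\neq0$ is orthogonal to $a(x)$, turning points included. This is clear if $N=2$. If $N=1$, then $b_0+b_1u$ has a root in $[v_-,v_+]$, so it equals $\pm(s\ell_--t\ell_+)$ with $s,t\geq0$. Since $\bK\leq0$ on $\Pi_\ell$ and $\bK(\ell\ell_-,\ell\ell_+)>0$, both numbers $\bK[\ell\ell_\pm]$ are negative. Hence $b^\tr Fb<0$, and the claim follows.

Therefore $W'$ is positive definite, and can be written as
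\begin{equation}\label{eq:Wp}
W'=\frac{\tilde a\tilde a^\tr}{\tilde\kappa\varphi^2}+\frac{a_\infty a_\infty^\tr}{\tilde\varrho}\,,\qquad\tilde a=\begin{pmatrix}1\\\tilde u\end{pmatrix}.
\end{equation}
Here $\tilde\kappa>0$, $\tilde\varrho>0$ and $\tilde u$ are smooth, even and periodic, with $\tilde u=u$ and $\tilde\kappa=\kappa/\ell^2$ at the turning points.

Take nonzero vectors $b_-\perp a(0)$ and $b_+\perp a(\Xi/2)$. The functions $b_\mp^\tr Wb_\mp$ increase on $(0,\Xi/2)$ and vanish at $0$ and $\Xi/2$ respectively. So
\begin{equation}\label{eq:indef}
b_-^\tr Wb_->0>b_+^\tr Wb_+\quad\mbox{on }(0,\Xi/2)\,.
\end{equation}
In addition, $\det W$ is smooth and equals $-C/\tilde\varrho$ at the turning points. Thus $\omega:=\sqrt{-\det W}$ is smooth, even and positive. We also view it as a continuous function of $v\in[v_-,v_+]$.

\paragraph{An auxiliary Floquet problem} Let $\theta$ be smooth, odd, periodic, and positive on $(0,\Xi/2)$. Then $\theta W$ is smooth and even. Let $\Phi$ be the fundamental matrix of
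\begin{equation}\label{eq:aux}
Z'=\theta\,W\jj\,Z\,,
\end{equation}
with $\Phi(0)=\id$. Its determinant is one. Write $\Phi\jj\Phi^*=\gamma\jj+G$, with $\gamma$ real and $G$ real symmetric, and set
$$\vartheta:=\arccos\Big(\max\big(-1,\min_{[0,\Xi/2]}\gamma\big)\Big)\,.$$

\begin{lemma}\label{lem:bend}
We have $\vartheta\geq\min\big(\pi,\,2\int_0^{\Xi/2}\theta\omega\big)$. If $\vartheta<\pi$, then for each sign \eqref{eq:aux} has a $(\pm\vartheta)$-periodic solution $Z_0$ such that $\oint\theta\,Z_0^*\jj Z_0<0$.
\end{lemma}
\begin{proof}
Denoting by $\det(\cdot,\cdot)$ the polar form of the determinant, we have
$$\gamma'=2\theta\det(W,G)\,,\qquad G'=2\gamma\theta W\,,\qquad\det G=\gamma^2-1\,,$$
with $\gamma(0)=1$, $G(0)=0$. Let $\eta=2\int_0^x\gamma\theta$ and $\Delta=\int_0^x\eta W'$. The latter integral converges because $\eta=O(x^2)$. On $(0,\Xi/2)$,
$$G=\eta W-\Delta\,.$$
For small $x>0$ we have $\eta>0$. Moreover $G$ is indefinite there by \eqref{eq:indef}, so that $|\gamma|<1$.

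As long as $|\gamma|<1$, $\eta$ stays positive. Otherwise we would have $G=-\Delta\leq0$ at its first zero, hence $\det G\geq0$. (If this zero is $\Xi/2$, it is a double one, and $\eta W$ still tends to $0$.) So $\Delta>0$, and expanding $\det(\eta W-G)\geq0$ gives
$$-\gamma'\geq\frac\theta\eta\,(\eta^2\omega^2+1-\gamma^2)\geq2\theta\omega\sqrt{1-\gamma^2}\,.$$
Thus $\gamma$ decreases until it possibly reaches $-1$, and $(\arccos\gamma)'\geq2\theta\omega$ meanwhile. This proves the first assertion. It also shows that $\gamma(\Xi/2)=\cos\vartheta$ if $\vartheta<\pi$, which we now assume.

Since $\Phi(-x)=\overline{\Phi(x)}$ and $\overline\Phi{}^{-1}=\jj\Phi^*\jj$, the monodromy over $[-\Xi/2,\Xi/2]$ is the value of $\gamma\,\id+G\jj$ at $\Xi/2$. There, $G\jj$ is $i$ times a real traceless matrix, and $(G\jj)^2=-\sin^2\vartheta\,\id$. The multipliers are therefore $\ee^{\pm i\vartheta}$, with real eigenvectors. Let $Z_0$ be the solution equal to such an eigenvector at $\Xi/2$, and put $\chi=\jj Z_0$, $g=Z_0^*\jj Z_0$. The quantity
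$$Z_0^*(\Phi\jj\Phi^*)^{-1}Z_0=\gamma g-\chi^*G\chi$$
is constant. At $\Xi/2$ both $g$ and $\chi^*G\chi$ vanish, because $b^\tr\jj b=0$ for all $b$. Hence $\chi^*G\chi=\gamma g$ everywhere. Since $g'=2\theta\,\chi^*W\chi$ and $\eta W=G+\Delta$, we get
$$\Big(\frac g\eta\Big)'=\frac{2\theta}{\eta^2}\,\chi^*\Delta\chi>0\quad\mbox{on }(0,\Xi/2)\,.$$
As $g(\Xi/2)=0$, $g$ is negative on this interval. Finally $Z_0(\Xi-x)=\overline{Z_0(x)}$, so $\theta g$ is even about $\Xi/2$.
\end{proof}

\paragraph{Choice of the frequency} Fix $\nu\in(0,\pi)$. We claim that there are $\tau>0$ and a positive solution $r=r(v)$ on $[v_-,v_+]$ of the Ermakov equation
\begin{equation}\label{eq:Erm}
r_{vv}=\tau^2\omega^2/r^3
\end{equation}
such that
\begin{equation}\label{eq:choice}
r\leq\ell\,,\qquad r(v_\pm)=\ell(v_\pm)\,,\qquad\vartheta=\nu\quad\mbox{for}\quad\theta:=\tau\varphi/r^2\,.
\end{equation}
Note that $r$ and $r_v$ are smooth functions of $x$, since they solve a smooth ODE in that variable.

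For $v_*\in[v_-,v_+]$ and $\tau\geq0$, let $r$ be the solution of \eqref{eq:Erm} tangent to $\ell$ at $v_*$. It is convex, so it stays above $\ell$ and exists on the whole interval. The ratio $r/\ell$ is nonincreasing before $v_*$ and nondecreasing after. Hence
$$(r/\ell)(v_+)-(r/\ell)(v_-)$$
is nonnegative for $v_*=v_-$ and nonpositive for $v_*=v_+$.

The angle $\vartheta$ is continuous in $(v_*,\tau)$ and vanishes for $\tau=0$. When $\tau\to\infty$, the difference between $r(v_*+t/\tau)$ and
$$\big(\ell(v_*)^2+\omega(v_*)^2t^2/\ell(v_*)^2\big)^{1/2}$$
tends to zero, uniformly in $v_*$ and for bounded $t$. On at least one side of $v_*$, the range of $t$ becomes a half-line. In the limit, this side contributes at least $\pi/2$ to $\int_0^{\Xi/2}\theta\omega\,\dif x=\int\tau\omega r^{-2}\dif v$. By Lemma \ref{lem:bend}, $\vartheta>\nu$ for all $v_*$ when $\tau$ is large enough.

The Poincar\'e--Miranda theorem now provides $(v_*,\tau)$ such that $\vartheta=\nu$ and $r/\ell$ takes equal values at $v_\pm$. The scaling $(r,\tau)\mapsto(\alpha r,\alpha^2\tau)$ preserves \eqref{eq:Erm} and $\theta$, and we use it to get $r(v_\pm)=\ell(v_\pm)$. Then $r\leq\ell$ by convexity.

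\paragraph{A comparison form} We work on $\nu$-periodic functions; the case of $-\nu$ is identical. On $\mathscr P_\nu$ we define
$$\fq[Z]:=\oint(Z'-\theta W\jj Z)^*(W')^{-1}(Z'-\theta W\jj Z)+\oint\theta\,Z^*\jj Z\,.$$
Given $\bV$ and the associated $P$, let $\psi=\partial_x^{-1}(\varphi P)$, which is smooth, and
$$Z:=rP-r_v\psi+\frac\tau r\,W\jj\psi\;\in\mathscr P_\nu\,.$$
With $Z_0$ the $\nu$-periodic solution from Lemma \ref{lem:bend}, we claim that
\begin{equation}\label{eq:comp}
\fh_\tau[\bV]\geq\fq[Z]\,,\qquad\fq(Z_0,Z)=0\,,\qquad\fq[Z_0]<0\,.
\end{equation}
The last inequality is given by that lemma.

Let $\hat m:=W'/r^2$. Since $F\leq0$ and $r\leq\ell$, we have $\hat m\geq m$. The function $P'^*m^{-1}P'-P'^*\hat m^{-1}P'$ is thus nonnegative. It is also bounded, by \eqref{eq:Wp} and because $r^2\tilde\kappa=\kappa$ at the turning points. Its finite part is therefore a true integral, and
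$$\fh_\tau[\bV]\geq\oint P'^*\hat m^{-1}P'-\tau\fb[\bV]\,.$$
Put $\rho:=P'+\tau\hat m\jj\psi$. As $\oint P'^*\jj\psi=-\fb[\bV]$, the right-hand side equals
\begin{equation}\label{eq:id1}
\oint\rho^*\hat m^{-1}\rho+\tau\fb[\bV]-\tau^2\oint(\jj\psi)^*\hat m\,\jj\psi\,.
\end{equation}
Using $(W\jj)^2=-\omega^2\id$ and \eqref{eq:Erm}, we compute
$$Z'-\theta W\jj Z=r\rho+\varphi\,(\tau^2\omega^2/r^3-r_{vv})\,\psi=r\rho\,.$$
So the first term in \eqref{eq:id1} is the first term in $\fq[Z]$.

For the other ones, let $\Psi=\psi/r$ and $\Psi_v=\Psi'/\varphi$. Then $Z=r^2\Psi_v+\tau W\jj\Psi$, and
\begin{align*}
\oint\theta Z^*\jj Z&=\tau\oint\varphi\,\big(r^2\Psi_v^*\jj\Psi_v-rr_{vv}\Psi^*\jj\Psi\big)+2\tau^2\,{\rm Re}\oint(\jj\Psi')^*W\jj\Psi\\
&=\tau\oint\varphi\,P^*\jj P-\tau^2\oint(\jj\Psi)^*W'\jj\Psi\,.
\end{align*}
Here we have integrated by parts and used $P=r\Psi_v+r_v\Psi$. Hence \eqref{eq:id1} equals $\fq[Z]$. Finally, $\theta Z=\tau(\Psi'+\theta W\jj\Psi)$, so that
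$$\fq(Z_0,Z)=\oint\theta Z_0^*\jj Z=\tau\oint(Z_0^*\jj\Psi)'=0\,.$$
This proves \eqref{eq:comp}, from which $\nn(\fh_\tau)\leq\nn(\fq)-1$. To obtain \eqref{eq:claim}, it remains to show that $\nn(\fq)\leq2$.

\paragraph{Index of the comparison form} For $t\in[0,1]$, let $\fq_t$ be defined as $\fq$, with $t\theta$ in place of $\theta$. Write $Z=(\zeta_1/\varphi)\tilde a-\zeta_2a_\infty$. As in \eqref{eq:a}, with $\tilde q=(\tilde\kappa\varphi')'/\varphi$,
$$\fq_0[Z]=\oint\tilde\kappa|\zeta_1'|^2+\tilde q|\zeta_1|^2+\tilde\varrho\,|\zeta_2'-\tilde u'\zeta_1/\varphi|^2\,.$$
This is nonnegative when $\zeta_1(0)=\zeta_1(\Xi/2)=0$, so $\nn(\fq_0)\leq2$.

The matrix $(W')^{-1}$ is smooth, and $(W')^{-1}Z'$ is a linear expression in $(\zeta,\zeta')$ with smooth coefficients. Since $a^\tr\jj a=0$, both $\theta W\jj Z$ and $\theta Z^*\jj Z$ are expressions in $\zeta$ alone with smooth coefficients. Thus $\fq_t$ is a continuous family of forms on $\nu$-periodic $\zeta\in H^1\times H^1$, with a fixed positive principal part. Its index is constant if no $\fq_t$ is degenerate.

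A null vector $\zeta$ of $\fq_t$ is smooth by ellipticity. So is $\chi_1:=(W')^{-1}(Z'-t\theta W\jj Z)$. With $\chi_2:=Z-W\chi_1$, the Euler--Lagrange equation and the definition of $\chi_1$ give
$$\chi_1'=t\theta\,\jj\chi_2\,,\qquad\chi_2'=-t\theta\omega^2\,\jj\chi_1$$
off the turning points. The second equation shows that $\chi_2$ has no pole, so this system holds everywhere. Its coefficients are odd about every turning point. All its solutions are therefore even about every turning point, hence periodic. As $\ee^{i\nu}\neq1$, we get $\chi_1=\chi_2=0$, and $Z=0$.

So $\nn(\fq)=\nn(\fq_0)\leq2$, and Theorem \ref{thm:suf} is proved.\qed

\section{Application to Korteweg--de Vries equations}\label{s:KdV}

\begin{theorem}\label{thm:KdV}
Let $N=1$. For any nonconstant periodic wave, the following properties are equivalent.
\begin{enumerate}
\item[(i)] The wave is spectrally stable.
\item[(ii)] The modulated system is weakly hyperbolic and $\nn(\Hess\Theta)=1$.
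\item[(iii)] For all $y\in\R$,
$$\tfrac14\Theta_{\mu\mu}\,y^4+\Theta_{\mu\lambda}\,y^3+(\Theta_{\lambda\lambda}+\Theta_{\mu c})\,y^2+2\Theta_{\lambda c}\,y+\Theta_{cc}\geq0\,.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem \ref{thm:nec} shows that (i) implies (ii). The polynomial in (iii) is $-\bK[\frac12(v-y)^2]$. So (iii) means that the binary quartic
$$R(s,t):=\bK[(s\ell_++t\ell_-)^2]=\sum_{j=0}^4\binom4jk_js^{4-j}t^j\,,\qquad k_j:=\oint\frac{\ell_+^{4-j}\ell_-^j}{\kappa\varphi^2}\,,$$
is nonpositive. The integrals $k_1,k_2,k_3$ are convergent and positive, and $k_2^2<k_1k_3$ by the Cauchy--Schwarz inequality.

\emph{If the spectrum of $\bS^{-1}\bK$ is real, then $R$ does not change sign.} In the basis $(\ell_+^2,\ell_+\ell_-,\ell_-^2)$, $\bK$ is the Hankel matrix of the $k_j$, and $\bS$ is a positive multiple of the form $4\pi_0\pi_2-\pi_1^2$. Up to a scaling of $\sigma$, the characteristic equation is
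$$4\sigma^3-(k_0k_4-4k_1k_3+3k_2^2)\,\sigma-\det\bK=0\,.$$
This is the classical resolvent cubic of $R$, whose discriminant has the same sign as that of $R$. So the discriminant of $R$ is nonnegative.

Now $R$ is not a product of real linear forms. Otherwise, by Rolle's theorem, $\partial_s\partial_tR=12(k_1s^2+2k_2st+k_3t^2)$ would be such a product too. If $R$ changed sign, it would thus have two simple real roots and two simple complex ones, and its discriminant would be negative.

\emph{(ii) implies (iii).} If not, $R\geq0$. By (ii), $\bK$ has signature $(+,-,-)$, so the set $\{\bK\geq0\}\setminus\{0\}$ consists of two opposite convex cones. The squares of nonzero affine functions form a connected set, hence lie in one of these cones. It follows that $\bK[\ell_1^2+\ell_2^2]\geq0$ and $\bK[\ell_1\ell_2]=\bK(\ell_1^2,\ell_2^2)\geq0$ for all affine $\ell_1,\ell_2$. Up to its sign, every element of $\Pi$ is of one of these two types. So $\bK\geq0$, which is absurd.

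\emph{(iii) implies (i).} Since $R\leq0$ and $k_1,k_3>0$, both $k_0$ and $k_4$ are negative. The function $t\mapsto R(1,t)/t^2$ thus has a maximum on $(0,\infty)$. After multiplying $\ell_-$ by a positive constant we may assume that it is reached at $t=1$, so that $k_0+2k_1=k_4+2k_3$.

Let $\ell=\ell_++\ell_-$. In the basis $(\ell\ell_+,\ell\ell_-)$ of $\Pi_\ell$, the matrix of $\bK$ has equal diagonal entries $k_0+2k_1+k_2$, and off-diagonal entries $k_1+2k_2+k_3>0$. Its largest eigenvalue is their sum, which is $R(1,1)/2\leq0$. Theorem \ref{thm:suf} applies.
\end{proof}

The examples in \cite{Courant} show that the index condition in (ii) cannot be removed in general. For most usual fluxes, however, it can.

\begin{corollary}\label{cor}
Consider a periodic wave of \eqref{eq:gKdV}. Assume that on its range $p$ is convex, or $p$ is concave, or $\partial_v^3p\leq0$. Then the wave is spectrally stable if and only if all the eigenvalues of $\bS^{-1}\Hess\Theta$ are real.
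\end{corollary}
\begin{proof}
By the previous proof, it suffices to show that $k_0$ or $k_4$ is negative. Write
$$\varphi^2=2\big(\mu+f(v)+\tfrac12cv^2-\lambda v\big)=\ell_-\ell_+h(v)\,.$$
The positive function $h$ is $-2$ times the divided difference at $(v_-,v,v_+)$ of the expression in parentheses. Under our assumptions it is monotone or concave. So it is minimal at an endpoint, say $v_+$. Then $g:=\ell_-^{5/2}h^{-3/2}$ is maximal at $v_+$, and
$$k_4=2\int_{v_-}^{v_+}\frac{g(v)-g(v_+)}{(v_+-v)^{3/2}}\,\dif v-\frac{4g(v_+)}{\sqrt{v_+-v_-}}<0\,.\qedhere$$
\end{proof}

For power laws $p=\pm v^n$ with integer $n\geq2$, this covers all waves except the sign-changing ones of $p=+v^n$ with $n$ odd. Those are covered by Theorem \ref{thm:KdV}.

\section{Application to the Euler--Korteweg system}\label{s:EK}

\begin{theorem}\label{thm:EK}
Let $N=2$. The wave is spectrally stable in each of the following cases.
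\begin{enumerate}
\item[(a)] The modulated system is weakly hyperbolic, and
\begin{equation}\label{eq:conv}
\Theta_{\mu\mu}\,y^2+2\Theta_{\mu\lambda_1}\,y+\Theta_{\lambda_1\lambda_1}>0\quad\mbox{for all }y\in[v_-,v_+]\,.
\end{equation}
\item[(b)] The modulated system is strictly hyperbolic, and $\Hess\Theta$ is positive on an eigenvector associated with a characteristic speed closest to $c$.
\end{enumerate}
Consider moreover a connected family of waves whose modulated system is strictly hyperbolic. If one of them satisfies \eqref{eq:conv} or (b), then all of them satisfy (b).
\end{theorem}
\begin{proof}
We view $\Pi={\rm span}(1,v)\otimes{\rm span}(1,u)$ as a space of $2\times2$ matrices. Then $\bS$ is twice the determinant. We shall only use \eqref{eq:pos} and ${\rm tr}\,(\bS^{-1}\bK)=0$.

Assume first that $\bS^{-1}\bK$ is diagonalizable over $\R$. It then has an $\bS$-orthonormal basis of eigenvectors. Recall that $SL_2(\R)\times SL_2(\R)$ covers the identity component of $O(2,2)$. We can thus choose bases of the two factors in which these eigenvectors are, up to signs and a factor $\sqrt2$,
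$$\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
There $\bS={\rm diag}(1,1,-1,-1)$. By the trace condition,
$$\bK={\rm diag}(\Sigma+d_+,\;\Sigma-d_+,\;\Sigma+d_-,\;\Sigma-d_-)\,,$$
and we may order the eigenvectors so that $d_\pm\geq0$.

Let $\ell_1,\ell_2,\beta$ be unit vectors in these bases, with polar angles $\alpha_1,\alpha_2,\phi$. A direct computation gives
\begin{multline}\label{eq:trig}
2\bK(\ell_1\beta,\ell_2\beta)=2\Sigma\cos(\alpha_1-\alpha_2)\\+d_+\cos(\alpha_1+\alpha_2-2\phi)+d_-\cos(\alpha_1+\alpha_2+2\phi)\,.
\end{multline}
The second line is a sinusoid in $\phi$. Its amplitude is at least $|d_+-d_-|$, with equality when $\alpha_1+\alpha_2\in\frac\pi2+\pi\Z$. If $\alpha_\pm$ are the angles of $\ell_\pm$, \eqref{eq:pos} thus implies
$$2\Sigma\cos(\alpha_+-\alpha_-)>|d_+-d_-|\,.$$
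In particular $\Sigma\neq0$. By \eqref{eq:trig} again, $\bK$ is definite on $\Pi_\ell$, with the sign of $\Sigma$, whenever the angle of $\ell$ lies in $\frac\pi4+\frac\pi2\Z$. There are two cases.
\begin{itemize}
\item If $\Sigma<0$, then $\ell_+$ and $\ell_-$ make an obtuse angle. The open cone that they span contains such an $\ell$. This $\ell$ is positive on $[v_-,v_+]$, and $\bK<0$ on $\Pi_\ell$.
\item If $\Sigma>0$, the same argument applies to $-\ell_+$ and $\ell_-$. It gives $y\in(v_-,v_+)$ such that $\bK>0$ on $\Pi_{v-y}$.
\end{itemize}
The second case is ruled out by \eqref{eq:conv}, which says that $\bK[v-y]<0$.

The diagonal entries of $\bK$ of largest modulus have the sign of $\Sigma$, and they correspond to the speeds closest to $c$. So the sign condition in (b) means that $\Sigma<0$, and Theorem \ref{thm:suf} applies. Along a strictly hyperbolic family, $\Sigma$ is continuous and never vanishes. This proves the last assertion.

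It remains to prove (a) in the presence of Jordan blocks. In a suitable real basis, $\bS^{-1}\bK$ is in Jordan form and $\bS$ is block diagonal, each block being plus or minus the antidiagonal unit matrix \cite{GLR}. Add $\varepsilon>0$ on the subdiagonal of each Jordan block. The resulting matrix is still $\bS$-symmetric and traceless, and it is diagonalizable over $\R$.

For small $\varepsilon$, the perturbed form $\bK_\varepsilon$ satisfies the open conditions \eqref{eq:pos} and \eqref{eq:conv}. It is thus negative on some $\Pi_{\ell_\varepsilon}$, with $\ell_\varepsilon$ a positive combination of $\ell_\pm$. In the limit, $\bK\leq0$ on $\Pi_\ell$ for some nonzero, nonnegative combination $\ell$. This $\ell$ is not a multiple of $\ell_-$, since $\bK[\ell_-\,(u-u(\Xi/2))]>0$ by \eqref{eq:K}. Likewise, it is not a multiple of $\ell_+$. So Theorem \ref{thm:suf} applies.
\end{proof}

\paragraph{Families issued from small amplitude waves} Condition \eqref{eq:conv} holds near any nondegenerate center of the profile ODE. Indeed, rescaled profiles converge smoothly to a cosine, say of angular frequency $k_0$. By \eqref{eq:K}, $\bK[v-y]$ then tends to $-\Xi/(\kappa k_0^2)$, uniformly in $y\in[v_-,v_+]$.

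For small waves, stability is thus equivalent to weak hyperbolicity. Furthermore, a strictly hyperbolic family of small waves remains spectrally stable, as the amplitude grows, for as long as strict hyperbolicity lasts. For such families, the hyperbolicity test carried out numerically in \cite[\S4]{BNR} is a test of full spectral stability.

\paragraph{Limits of the modulational criterion} The analogue of Theorem \ref{thm:KdV} fails for $N=2$, as we prove in Appendix \ref{a:cex}.

\begin{proposition}\label{prop:cex}
There is an Euler--Korteweg system in mass Lagrangian coordinates, with a Korteweg energy, that has a periodic wave with the following properties. Its modulated system is strictly hyperbolic, $\nn(\Hess\Theta)=2$, and yet it is spectrally unstable to perturbations of twice its period.
\end{proposition}

Among strictly hyperbolic waves, Theorems \ref{thm:nec} and \ref{thm:EK} leave open exactly the case in which $\nn(\Hess\Theta)=2$ and the sign in (b) is reversed. Proposition \ref{prop:cex} shows that this case contains unstable waves. We do not decide here whether it also contains stable ones.

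\appendix
\section{A real co-periodic eigenvalue}\label{a:real}

Assume that some real, even, periodic $\bV$ satisfies \eqref{eq:constr} and $\fa[\bV]<0$. We show that $\Lin$ has a positive co-periodic eigenvalue. The argument is the usual splitting into even and odd parts, see \cite{Grillakis,KD}.

On odd periodic functions, $\dot v$ vanishes at the turning points. So $\bA$ is nonnegative there, with kernel $\R\bU'$. Let $\mathscr X$ be the space of real, even, periodic $\bV$ in the energy space that satisfy \eqref{eq:constr}. For $\bV\in\mathscr X$, the odd primitive $\bJ^{-1}\partial_x^{-1}\bV$ is orthogonal to $\bU'$. Hence there is an odd periodic $\widetilde\bV$, unique modulo $\bU'$, such that $\Lin\widetilde\bV=\bV$.

The form $\mathfrak c[\bV]:=\fa[\widetilde\bV]$ is positive definite and weakly continuous on $\mathscr X$. By compactness, $\|\dot v\|_{L^2}^2\leq\varepsilon\|\bV\|_{\mathscr X}^2+C_\varepsilon\mathfrak c[\bV]$ for all $\varepsilon>0$. So $\fa+C\mathfrak c$ is coercive for large $C$, and $\fa/\mathfrak c$ attains its infimum, which is a negative number $-z^2$. A minimizer satisfies
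$$\bA\bV-z^2\bJ^{-1}\partial_x^{-1}\widetilde\bV\in\R^N+\R\,\bJ^{-1}\bU\,.$$
Applying $\bJ\partial_x$, and modifying $\widetilde\bV$ by a multiple of $\bU'$, we get $\Lin\bV=z^2\widetilde\bV$. Then $\bV+z\widetilde\bV$ is an eigenfunction for the eigenvalue $z>0$.

\section{A concrete counterexample}\label{a:cex}

We prove Proposition \ref{prop:cex}. Given smooth positive functions $w_1,w_2$ of $v$, take
$$\kappa=\frac{w_1^3}{w_2}\,,\qquad f=\frac{v^2}2+\frac{w_1(1-v^2)}{2w_2}\,,\qquad\mathscr I=\frac{u^2}2\,,\qquad\bp=(0,0,0,-1)\,.$$
There is a periodic wave with range $[-1,1]$, for which $u=v$ and
$$\dif x=\frac{w_1\,|\dif v|}{(1-v^2)^{1/2}}\,,\qquad\frac{\dif x}{\kappa\varphi^2}=\frac{w_2\,|\dif v|}{(1-v^2)^{3/2}}\,.$$
(A translation of $v$ makes the range positive, if desired.)

We start from $w_1=\varepsilon$, $w_2=1$, and denote by $\bK_0$ the corresponding form. We then add a narrow bump of mass $\Lambda$ at $v=0$ to the second measure, and one at $v=\frac12$ to the first. We choose $\varepsilon$ small, then $\Lambda$ large, and finally the width of the bumps small. All the conditions to be checked are open, so we may let this width go to zero.

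Let $\be_1=\be(0,0)$ and $\be_2=\be_u|_{v=1/2}$. In the limit,
$$\bK=\bK_0+2\Lambda(\be_1\be_1^\tr+\be_2\be_2^\tr)\,.$$
By \eqref{eq:Y} and \eqref{eq:null}, each of the four passages through a bump inserts a factor $\id-z\Lambda\bS^{-1}\be_i\be_i^\tr$ in $\bM(z)$. As polynomials, $\bS^{-1}\be_1=vu$ and $\bS^{-1}\be_2=\frac12-v$. In particular $\be_1\cdot\bS^{-1}\be_2=\frac12$.

\paragraph{Modulated system} The plane $\Pi_0$ annihilated by $\be_1$ and $\be_2$ is spanned by $v$ and $u(2v-1)$. The form $\bS$ has signature $(+,-)$ on it. Along the wave, its elements are the functions $sv+tv^2$, on which $\bK_0$ equals $-2\pi s^2-3\pi t^2+O(\varepsilon)$. So $\bK_0$ is negative definite on $\Pi_0$.

For large $\Lambda$, $\bK$ thus has signature $(+,+,-,-)$. Two eigenvalues of $\bS^{-1}\bK$ are $\pm\Lambda+O(1)$. The other two converge to those of $\bK_0$ relative to $\bS$ on $\Pi_0$, which are real and of opposite signs. Hence \eqref{eq:W} is strictly hyperbolic, and $\nn(\Hess\Theta)=2$.

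\paragraph{Instability} The function $D(z)=\det(\bM(z)+\id)$ is real entire, of order at most one. We have $D(0)=16$, and $D'(0)=0$ by \eqref{eq:null}. If all its zeros were imaginary, Hadamard's theorem would give $D=16\prod(1+z^2/\tau_j^2)$, whose Taylor coefficients are nonnegative. It is thus enough to show that the coefficient of $z^4$ is negative.

Consider any ordered product of factors $\id-zm_j\bS^{-1}{\bf f}_j{\bf f}_j^\tr$. Set $g_{jk}={\bf f}_j\cdot\bS^{-1}{\bf f}_k$, and assume that $g_{jj}=0$. Let $L$ be the strictly lower triangular part of $(g_{jk})$, and ${\bf m}={\rm diag}(m_j)$. The product equals $\id-z\bS^{-1}{\bf F}{\bf m}(\id+zL{\bf m})^{-1}{\bf F}^\tr$, where ${\bf F}$ has columns ${\bf f}_j$. So the corresponding determinant $D$ is $16\det(\id+\frac z2(L-L^\tr){\bf m})$, in which the coefficient of $z^4$ is
\begin{equation}\label{eq:Pf}
\sum_{i<j<k<l}m_im_jm_km_l\,(g_{ij}g_{kl}-g_{ik}g_{jl}+g_{il}g_{jk})^2\,.
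\end{equation}

In our case the coefficient of $z^4$ is a polynomial in $\Lambda$, of degree at most four. Its term in $\Lambda^4$ only involves the four bumps, and vanishes by \eqref{eq:Pf}. Its term in $\Lambda^3$ is linear in the first order terms of the transfer matrices between the bumps. These are integrals of $-\bS^{-1}{\bf k}$, so we may again compute it from \eqref{eq:Pf}.

Take both passages through $\be_1$, one passage through $\be_2$, and a background vector ${\bf f}$. The square in \eqref{eq:Pf} equals $(\be_1\cdot\bS^{-1}{\bf f})^2$ if ${\bf f}$ comes from the part of the orbit where $v<0$, and vanishes otherwise. The same holds with $\be_1$ and $\be_2$ exchanged, for the part where $v>\frac12$. The coefficient of $\Lambda^3$ is therefore
$$4\int_{-1}^0\frac{v^4\,\dif v}{(1-v^2)^{3/2}}+4\int_{1/2}^1\frac{(v-\frac12)^2\,\dif v}{(1-v^2)^{3/2}}+O(\varepsilon)\,.$$
The first finite part equals $-3\pi/4$. The second is negative as in Corollary \ref{cor}, because $(v-\frac12)^2(1+v)^{-3/2}$ increases on $[\frac12,1]$. So $D$ has a zero off the imaginary axis for large $\Lambda$.\qed

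\end{document}
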